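\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}

\newtheorem{mtheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ot}{\tilde{\mathcal{O}}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\dyck}{\mathsf{dyck}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\LED}{\textsf{LED}}
\newcommand{\df}[1]{\lVert #1\rVert}
\newcommand{\gr}[1]{\llbracket #1\rrbracket}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ttL}{\mathtt{L}}
\newcommand{\ttR}{\mathtt{R}}

\title{Equivalence of Language Edit Distance and Friends}
\author{Claude}
\date{Autonomous unpublished manuscript}

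\begin{document}
\maketitle

\begin{abstract}
Language Edit Distance, RNA Folding, and Dyck Edit Distance share the same best known running time, $n^{(3+\omega)/2+o(1)}$. The last two are very special cases of the first. We prove that they are nevertheless just as hard. For every fixed context-free language, the edit distance from a length-$n$ string to the language can be read off from one RNA Folding instance of length $n^{1+o(1)}$ over four letters. Hence the three problems have the same time exponent, and for RNA Folding this exponent is the same over four letters as over unbounded alphabets. The reduction is deterministic and assumes no conjecture.

The equivalence also holds when the string undergoes updates. In addition, we construct a single string of length $\Ot(n^{k+1})$ into which any $n$-vertex instance of $3k$-Clique can be loaded with $\Ot(n^2)$ updates. Update time $N^{\omega-\varepsilon}$, even with algebraic techniques and arbitrary polynomial preprocessing, would therefore beat the $n^{\omega k}$ bound for $3k$-Clique after a precomputation that does not depend on the graph.
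\end{abstract}

\section{Introduction}

For a fixed context-free language $L$, the Language Edit Distance Problem (\LED) asks how many insertions, deletions, and substitutions it takes to turn a given string into a member of $L$ \cite{AP72}. Testing whether the answer is zero is context-free recognition, which Valiant solved in time $n^{\omega+o(1)}$ \cite{Val75}.\footnote{Here $\omega$ is the matrix multiplication exponent; a recent preprint shows $\omega\le 9/4$ \cite{Ope26}. The notation $\Ot(\cdot)$ suppresses polylogarithmic factors.} Two special cases have a literature of their own. In Dyck Edit Distance, $L$ consists of the well-balanced strings of parentheses. In RNA Folding \cite{NJ80}, one seeks the largest number of non-crossing $\mathtt{A}$--$\mathtt{U}$ and $\mathtt{C}$--$\mathtt{G}$ pairs, or equivalently the fewest deletions after which every letter can be paired.

The three problems have so far advanced together. Bringmann, Grandoni, Saha, and Vassilevska Williams \cite{BGSV19} gave the first truly subcubic algorithms by reducing them to scored parsing for bounded-difference grammars. The best bound is now $n^{(3+\omega)/2+o(1)}$ \cite{CDXZ22,JPSX26}. On the hardness side, Abboud, Backurs, and Vassilevska Williams \cite{ABV15} gave separate reductions from $k$-Clique, showing that time $\Oh(n^{\omega-\varepsilon})$ for any of them would improve the classical clique algorithm \cite{NP85}. Chang \cite{C15} proved the same for RNA Folding over four letters, and reduced that problem to Dyck Edit Distance.

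These bounds leave room for the problems to have different complexities. The two special languages are recognized in linear time. Their grammars have a single nonterminal, so their dynamic programs carry no state. To our knowledge, not even context-free \emph{recognition} was known to reduce to either problem.

\begin{center}
\textit{Question 1: Are RNA Folding and Dyck Edit Distance easier than general \LED?}
\end{center}

Chang \cite{C15} also pointed out that the role of the alphabet is unresolved. RNA Folding over two letters takes linear time, and the clique lower bound does not compare four letters with more.

\begin{center}
\textit{Question 2: Is RNA Folding easier over four letters than over a large alphabet?}
\end{center}

\subparagraph{The Dynamic Setting.}
The edit distance of two strings of length $N$ can be maintained in $\Ot(N)$ time per update \cite{CKM20}. Hu, Nogler, and Saha \cite{HNS25} asked whether Tree Edit Distance, Dyck Edit Distance, and RNA Folding enjoy a similar advantage over recomputation. For the last two they ruled it out for \emph{combinatorial} algorithms with preprocessing time $\Oh(N^{4-\varepsilon})$, assuming the Combinatorial $k$-Clique Conjecture. The fastest static algorithms, however, are algebraic. Conjectures can also fail: the Min-Weight $k$-Clique Conjecture, on which \cite{HNS25} base their bound for weighted Tree Edit Distance, has since been refuted \cite{AV26}. This makes it desirable to relate the problems directly.

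\begin{center}
\textit{Question 3: Can algebraic techniques, heavy preprocessing, or the simplicity of the language\\ make dynamic RNA Folding and Dyck Edit Distance easy?}
\end{center}

\paragraph*{Our Results.}

Our main result applies to \emph{erasable} scored grammars. These are grammars in binary form whose rules have nonnegative integer costs and in which every nonterminal can derive the empty string. They capture \LED{} for every context-free language, its insertion-only variant, and all bounded-difference grammars of \cite{BGSV19}; see Section~\ref{sec:prelims}.

\begin{mtheorem}\label{thm:static}
Fix an erasable scored grammar. There is a deterministic $n^{1+o(1)}$-time algorithm that, given a string $S$ of length $n$, either reports correctly that $S$ has no derivation, or outputs a string $R\in\{\mathtt{A},\mathtt{C},\mathtt{G},\mathtt{U}\}^*$ and an integer $K$ such that the cheapest derivation of $S$ has cost
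\[
K-\score(R).
\]
Here $\score(R)$ is the RNA Folding optimum of $R$. RNA Folding and Dyck Edit Distance over unbounded alphabets likewise reduce in time $n^{1+o(1)}$ to one four-letter RNA Folding instance.
\end{mtheorem}

The \emph{exponent} of a problem is the infimum of all $c\ge1$ for which it can be solved in time $\Oh(n^c)$. Together with Chang's reduction, Main Theorem~\ref{thm:static} answers the first two questions in the negative.

\begin{corollary}\label{cor:equiv}
The following numbers are equal:
\begin{enumerate}[(i)]
\item the exponent of RNA Folding, over four letters or over unbounded alphabets;
\item the exponent of Dyck Edit Distance, over ten letters or over unbounded alphabets;
\item the largest exponent of \LED{} over all fixed context-free languages;
\item the largest exponent of scored parsing over all fixed erasable grammars.
\end{enumerate}
In particular, an $\Oh(n^c)$-time algorithm for RNA Folding recognizes every context-free language in time $n^{c+o(1)}$.
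\end{corollary}

For the third question, consider data structures that maintain a string of length at most $N$ under insertions, deletions, and substitutions. As in \cite{HNS25}, we write $p(N)$, $u(N)$, and $q(N)$ for their preprocessing, update, and query times. First, the simplicity of the language does not help.

\begin{mtheorem}\label{thm:dynamic}
Suppose that dynamic RNA Folding over four letters, or dynamic Dyck Edit Distance over ten letters, has a data structure with $p(N)=\Oh(N^{a})$ and $u(N)+q(N)=\Oh(N^{b})$, where $a\ge1$ and $b\ge0$. Then dynamic \LED{} for every fixed context-free language has one with $p(N)=N^{a+o(1)}$ and amortized $u(N)+q(N)=N^{b+o(1)}$.
\end{mtheorem}

The converse is immediate, since both problems are instances of \LED. Second, a short sequence of updates can already express an entire static clique instance.

\begin{mtheorem}\label{thm:universal}
Fix $k\ge1$. For every $n$, one can construct in time $\Ot(n^{k+1})$ a four-letter string $U$ with the following property. Given any graph $G$ on $n$ vertices, one can compute in time $\Ot(n^2)$ a sequence of insertions into $U$ after which the RNA Folding optimum reveals whether $G$ has a $3k$-clique. The same holds for Dyck Edit Distance over ten letters.
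\end{mtheorem}

A data structure with $u(N)+q(N)=\Oh(N^b)$ thus detects $3k$-cliques in time $\Ot(n^{b(k+1)+2})$ per graph, after a preprocessing that never sees the graph. For $b<\omega$ and large $k$, this is polynomially below the $n^{\omega k}$ bound of \cite{NP85}. Unlike in \cite{HNS25}, the algorithm may be algebraic and $p(N)$ may be any polynomial. The statement also holds for dynamic membership in a fixed context-free language. There it matches recomputation by Valiant's algorithm and strengthens the $N^{\omega-1}$ barrier of \cite{SSTVZ21}.

We do not determine the common exponent in Corollary~\ref{cor:equiv}. We also leave open whether unweighted Tree Edit Distance, which has the same best known running time \cite{NPSVXY25}, belongs to this equivalence class.

\section{Overview}

A word can be folded completely exactly when it is trivial in the free group, and the least number of unpaired letters is the cancellation norm of that group (see, e.g., \cite{BGKM16}). Our starting point is Greibach's hardest context-free language \cite{Gre73}: to parse a string, choose one short word of parentheses per position so that the concatenation cancels. We must make such a choice exact for \emph{optimization}, although RNA Folding has no way to forbid anything. Breaking a constraint merely leaves a few letters unpaired.

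\subparagraph*{From Grammars to Lattices.}
One illegal change of nonterminal may save $\Omega(n)$ edits, so a constant penalty does not deter it. We separate the constraints of a grammar into two kinds. Within a strongly connected component, a violation of the stack discipline can be repaired at constant cost. All remaining constraints can be checked by a finite-state device with polylogarithmically many states per position. The result is a \emph{lattice}: a narrow layered graph in which we seek a cheap path whose word folds well.

\subparagraph*{From Lattices to Menus.}
The finite-state constraints must hold exactly, but a penalty of $\Omega(n)$ at each position would take quadratic length. We instead use $\Oh(\sqrt{\log n})$ nested levels of blocks, with one copy of each block for each feasible pair of boundary states. A violation inside a copy can be repaired within that copy, so its penalty only needs to be as large as the copy. The result is a \emph{menu}: a list of words from which any sublist may be selected. This is a priced version of subset sum in a free group \cite{MNU15}.

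\subparagraph*{From Menus to Four Letters.}
A word $Z$ becomes optional when written as $RZR^{-1}$ with fresh letters $R$. Either $R$ is paired and seals off $Z$, or we pay for $R$ and expose $Z$. To shrink the alphabet, we encode a letter $\sigma$ as $h_\sigma a h_\sigma^{-1}$ for a \emph{key} $h_\sigma$. This is not faithful on arbitrary words, since by damaging a few keys one can cancel $\sigma^m$ against $\bar\tau^m$ for any $m$. We show that such bulk cancellations are the only loss, and we make our words immune to them.

\subparagraph*{Organization of the Paper.}
Section~\ref{sec:prelims} contains definitions and the results we cite. Sections~\ref{sec:grammar}, \ref{sec:menu}, and~\ref{sec:four} carry out the three steps and prove Main Theorem~\ref{thm:static}. Section~\ref{sec:dynamic} proves Main Theorems~\ref{thm:dynamic} and~\ref{thm:universal}.

\section{Preliminaries}\label{sec:prelims}

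\subparagraph*{Words and RNA Folding.}
Each \emph{label} $\sigma$ gives two complementary \emph{letters} $\sigma$ and $\bar\sigma$, of signs $+1$ and $-1$. The RNA alphabet has two labels. The \emph{excess} of a collection of letters with a common label is the sum of their signs. The inverse $W^{-1}$ of a word is its reverse with every letter complemented. A word is \emph{trivial} if it equals $1$ in the free group on the labels. A \emph{fresh word} consists of distinct new labels.

A \emph{folding} of $W$ is a set of disjoint, non-crossing pairs of positions holding complementary letters. We write $\score(W)$ for the largest size of a folding, and call
$\df{W}:=|W|-2\,\score(W)$
the \emph{defect} of $W$. The \emph{$t$-fold thickening} $W^{(t)}$ replaces each $\sigma$ by $\sigma_1\cdots\sigma_t$ and each $\bar\sigma$ by $\bar\sigma_t\cdots\bar\sigma_1$, where the $\sigma_j$ are distinct new labels. The following properties are immediate from the definitions.

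\begin{fact}\label{fact}
\begin{enumerate}[(i)]
\item $\df W=0$ if and only if $W$ is trivial.
\item Inserting or deleting one letter changes the defect by at most $1$.
\item If the labels are split into disjoint sets, then $\df W$ is at least the sum of the defects of the projections of $W$ onto these sets. The defect of a word with one label is its absolute excess.
\item $\df{W^{(t)}}=t\df W$.
\end{enumerate}
\end{fact}

\begin{lemma}[\cite{ABV15}]\label{lem:weights}
Give each label a positive integer weight, and obtain $W'$ from $W$ by repeating each letter as many times as its weight. Then $\df{W'}$ is the least total weight of the unpaired letters in a folding of $W$.
\end{lemma}

\subparagraph*{Dyck Edit Distance.}
Let $\dyck(S)$ be the edit distance from $S$ to the set of well-balanced strings. We use its standard description by non-crossing partial matchings (see \cite{ABV15,C15}). An unmatched position costs $1$. A pair $i<j$ costs $0$ if $S[i]$ is an opening parenthesis and $S[j]$ closes it. Any other pair is allowed, at cost $1$, if $S[i]$ is opening or $S[j]$ is closing.

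\begin{lemma}[\cite{C15}]\label{lem:chang}
There is a letter-by-letter encoding $\phi$ of four-letter RNA strings by strings over ten parentheses such that $\dyck(\phi(R))=|\phi(R)|/2-2\,\score(R)$ for all $R$.
\end{lemma}

\subparagraph*{Scored Grammars.}
A \emph{scored grammar} is a context-free grammar whose rules have nonnegative integer costs. We write $s(X,S)$ for the least cost of deriving $S$ from $X$, and $s(X,S)=\infty$ if there is no derivation. The grammar is \emph{erasable} if all rules have the form $X\to YZ$, $X\to a$, or $X\to\varepsilon$, and $s(X,\varepsilon)<\infty$ for every nonterminal $X$. Grammars are fixed, and constants may depend on them.

We allow \LED{} to have any fixed nonnegative integer edit costs. With cost $1$ for insertions and deletions and cost $2$ for substitutions, the distance to the trivial words is the defect. The construction of \cite{AP72} expresses \LED{} by an erasable grammar, as follows. Take a grammar for $L$ in Chomsky normal form without useless symbols, with all costs $0$. For each rule $X\to a$, add $X\to b$ at the cost of changing $b$ into $a$, and $X\to\varepsilon$ at the cost of inserting $a$. Add a nonterminal $D$ with rules $D\to b$ at the cost of deleting $b$, and free rules $D\to\varepsilon$, $X\to DX$, and $X\to XD$. The grammar stays erasable if deletions or substitutions are left out.

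A scored grammar in Chomsky normal form has \emph{bounded difference} \cite{BGSV19} if adding a terminal at either end of a nonempty string $S$ changes every $s(X,S)$ by at most a constant $w$. After removing unproductive nonterminals, fix a terminal $a$ and give every nonterminal an $\varepsilon$-rule of cost $\kappa:=w+\max_Y s(Y,a)$. The grammar becomes erasable, and the scores of nonempty strings do not change. This follows by induction on derivations, because a rule $X\to YZ$ of cost $c$ satisfies
$s(X,S)\le s(X,aS)+w\le c+\kappa+s(Z,S)$,
and symmetrically when $Z$ is erased.

We need Greibach's normal form \cite{Gre65} with costs. After removing $\varepsilon$-rules and unit rules at their least costs, it is the normal form theorem for proper algebraic systems, applied to the $(\min,+)$ semiring.

\begin{lemma}[{\cite[Chapter IV]{SS78}}]\label{lem:gnf}
For every scored grammar, there is one that gives each nonempty string the same score and whose rules all have the form $A\to tB_1\cdots B_k$, with a terminal $t$ and $k\ge0$ nonterminals $B_j$.
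\end{lemma}

\subparagraph*{Anchors.}
For $z\ge1$, let $2^{\nu}$ be the largest power of two dividing $z$. The \emph{window} of $z$ is the integer interval $[z-2^\nu,z+2^\nu)$. Windows with equal $\nu$ are disjoint, so an integer lies in the windows of $\Oh(\log n)$ values $z\le n$. For $0\le i<j$, the \emph{anchor} of $(i,j]$ is its element $z$ with the largest $\nu$. It satisfies $i<z\le j$, and its window contains both $i$ and $j$.

\subparagraph*{Lattices and Menus.}
Our reduction passes through two intermediate problems.

\begin{definition}
A \emph{lattice} of length $n$ is a directed multigraph with vertex layers $0,\dots,n$. Every edge goes from one layer to the next and carries a word and a nonnegative integer \emph{price}. Layer $0$ consists of the source and layer $n$ of the sink. The lattice has \emph{width} at most $m$ if $m$ bounds the numbers of vertices and edges per layer, the word lengths, and the prices. A \emph{solution} is a source--sink path.
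\end{definition}

\begin{definition}
A \emph{menu} is a sequence of \emph{items}. Each item has a word $Z$, in which no label occurs twice, and a nonnegative integer price $p$. It is either \emph{optional} or \emph{mandatory}, and mandatory items have price $0$. The \emph{size} of the menu is $\sum(1+|Z|+p)$. A \emph{solution} is a subsequence containing all mandatory items.
\end{definition}

In both problems, the word of a solution is the concatenation of its words, and its price is the sum of its prices. The \emph{value} $\val$ of an instance is the minimum of price plus defect over all solutions. The instance is \emph{tight} if a solution with a trivial word attains this minimum.

\section{From Grammars to Lattices}\label{sec:grammar}

Fix an erasable grammar with start symbol $X_0$. With the dynamic setting in mind, we allow slightly more general inputs. A \emph{profile} assigns to each position $i\in\{1,\dots,n\}$ and terminal $a$ a cost $c_i(a)$, which is either $\infty$ or a nonnegative integer bounded by a constant. For a symbol $Y$ and $0\le i<j\le n$, let
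\[
s(Y,i,j):=\min_{a_{i+1},\dots,a_j}\Big(s(Y,a_{i+1}\cdots a_j)+\sum_{l=i+1}^{j}c_l(a_l)\Big),
\]
where a terminal derives only itself, at cost $0$. A string $S$ corresponds to the profile with $c_i(S[i])=0$ and all other costs infinite.

\begin{lemma}\label{lem:grammar}
Given a profile, one can construct in time $\Ot(n)$ a lattice of length $n$ and width $\log^{\Oh(1)}n$ with the following properties. If $s(X_0,0,n)=\infty$, it has no solution. Otherwise, it is tight and has value $s(X_0,0,n)$. Changing finite costs $c_i(a)$ to other finite costs affects only the prices of the edges entering layer $i$.
\end{lemma}

\subparagraph*{Local Derivations.}
Draw an arc from $X$ to $Y$ whenever $Y$ occurs in a rule for $X$. Fix a nonterminal $X$, and let $\cC$ be its strongly connected component. A \emph{local derivation} is a derivation tree from $X$ that expands all nonterminals of $\cC$ and no others. Each leaf that is a nonterminal $Y$ is either kept or \emph{erased}, and erasing it costs $s(Y,\varepsilon)$. The \emph{yield} is the sequence of terminal leaves and kept leaves.

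Call $\cC$ \emph{branching} if one of its rules has two nonterminals of $\cC$ on the right. If $\cC$ is not branching, a local derivation is a chain of rules that each have one nonterminal of $\cC$ on the right, followed by a \emph{final} rule that has none. In this case we tag the leaves. A leaf of a non-final rule gets the tag $\ttL$ or $\ttR$ according to its side. A leaf of a final rule is called \emph{central}, and its tag records the rule and its position in that rule.

Let $\Delta$ be the finite alphabet of possible yield symbols, including tags. For $t\in\Delta^*$, let $f(t)$ be the least cost of a local derivation with yield $t$. Then $f$ is the score function of a scored grammar over $\Delta$. Cutting a derivation where it leaves $\cC$ gives
\begin{equation}\label{eq:local}
s(X,i,j)=\min\Big(f(t_1\cdots t_r)+\sum_{l=1}^r s(t_l,i_{l-1},i_l)\Big),
\end{equation}
where the minimum ranges over $r\ge1$, $t_l\in\Delta$, and $i=i_0<\dots<i_r=j$, and $s$ ignores tags.

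Define a regular language $\cR$ as follows. If $\cC$ is branching, then $\cR=\Delta^*$. Otherwise, a word of $\cR$ consists of $\ttL$-symbols, then a subsequence of the tagged right-hand side of one final rule, then $\ttR$-symbols. In both cases $\cR$ contains every yield and is closed under taking subsequences.

\begin{claim}\label{clm:splice}
There is a constant $c$ such that:
\begin{enumerate}[(i)]
\item deleting one symbol from $t$ increases $f(t)$ by at most $c$;
\item $f(\alpha\gamma\beta)\le f(\alpha\beta)+f(\gamma)+c$ whenever $\alpha\gamma\beta\in\cR$.
\end{enumerate}
\end{claim}

\begin{proof}
For (i), erase the leaf if it is a nonterminal. If it comes from a rule $Y\to a$, replace that rule by a derivation of $\varepsilon$ from $Y$.

For (ii), we may assume that the right-hand side is finite and $\gamma$ is nonempty. From any nonterminal of $\cC$ we can pass to any nonterminal that occurs in a rule of $\cC$, at constant cost and without producing other symbols: follow a path of rules and derive $\varepsilon$ from all side branches. Call this a \emph{detour}.

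Suppose that $\cC$ is branching. Using a branching rule and three detours, we can place any two subtrees side by side under any nonterminal of $\cC$ at constant cost. This proves (ii) if $\alpha$ or $\beta$ is empty. Otherwise, in an optimal derivation of $\alpha\beta$, take the lowest common ancestor of the last symbol of $\alpha$ and the first symbol of $\beta$. It has two subtrees. Place an optimal derivation of $\gamma$ between them by applying the previous operation twice.

Now suppose that $\cC$ is not branching. Take optimal chains for $\alpha\beta$ and $\gamma$ and remove their final rules. Let $\alpha',\gamma',\beta'$ be the three words without their central symbols. We insert the second chain into the first as follows.
\begin{itemize}
\item If $\gamma'$ is empty or has both tags, insert it at the end. In the latter case $\alpha'$ has only $\ttL$-symbols and $\beta'$ only $\ttR$-symbols.
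\item If $\gamma'$ is nonempty and has only $\ttL$-symbols, then so does $\alpha'$. Insert it right after the rule producing the last symbol of $\alpha'$, or at the start if $\alpha'$ is empty.
\item If $\gamma'$ is nonempty and has only $\ttR$-symbols, then so does $\beta'$. Insert it right after the rule producing the first symbol of $\beta'$, or at the start if $\beta'$ is empty.
\end{itemize}
The combined rules produce $\alpha'\gamma'\beta'$. Since $\alpha\gamma\beta\in\cR$, its central symbols come from a single final rule. Append that rule and erase its unused leaves; if there are no central symbols, append a derivation of $\varepsilon$. At most three detours make the result a valid chain, and the added cost is constant.
\end{proof}

\subparagraph*{Scripts.}
Apply Lemma~\ref{lem:gnf} to $f$ and remove useless nonterminals. A \emph{script} is a nonempty sequence of rules $A_l\to t_lB_{l,1}\cdots B_{l,k_l}$ of this grammar, for $l=1,\dots,r$, such that $A_1$ is the start symbol. We call its elements \emph{steps}. Step $l$ has the \emph{control word}
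\[
\bar A_l\,B_{l,k_l}\cdots B_{l,1},
\]
except that $\bar A_1$ is omitted. The control word of the script is the concatenation of these. A folding is \emph{forward} if in each pair the unbarred letter comes first. The rules of a leftmost derivation form a script whose control word has a complete forward folding. The next claim is a robust converse.

\begin{claim}\label{clm:repair}
There is a positive integer constant $\lambda$ with the following property. Suppose that a script has total rule cost $P$, that $t_1\cdots t_r\in\cR$, and that its control word has a forward folding with $u$ unpaired letters. Then $f(t_1\cdots t_r)\le P+\lambda u$.
\end{claim}

\begin{proof}
If $B_{l,j}$ is paired with $\bar A_{l'}$, make step $l'$ the $j$-th child of step $l$; note that $l<l'$. This gives a forest of partial derivation trees. Its roots are step $1$ and the steps whose barred letter is unpaired, so it has at most $u+1$ trees. Each unpaired unbarred letter is a missing child. Since pairs do not cross, the children of a step occur in their correct order, and all descendants of a child precede the next child. Hence the preorder of each tree is the order of its steps in the script.

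Consider a tree $T$ with rule cost $P_T$, yield $t_T$, and $u_T$ unpaired letters. Fill each missing child with a fixed derivation. If the root is not step $1$, also put $T$ into a fixed context that derives its root from the start symbol. This adds $\Oh(u_T)$ to the cost and $\Oh(u_T)$ symbols to the yield. Removing these symbols by Claim~\ref{clm:splice}(i) gives $f(t_T)\le P_T+\Oh(u_T)$.

The tree whose root comes last occupies consecutive steps. Indeed, a step of another tree lying between two of its steps would be enclosed by one of its pairs. That entire tree would then be enclosed, and would have a later root. We can therefore remove the trees one at a time, in decreasing order of their roots, each as a contiguous part of what remains. All intermediate yields are subsequences of $t_1\cdots t_r$, so they lie in $\cR$. Applying Claim~\ref{clm:splice}(ii) at most $u$ times gives
$f(t_1\cdots t_r)\le\sum_T f(t_T)+cu\le P+\Oh(u)$.
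\end{proof}

We can now construct the lattice.

\begin{proof}[Proof of Lemma~\ref{lem:grammar}]
A \emph{network} is defined like a lattice, except that instead of a source and a sink it has sets of \emph{entries} and \emph{exits} in arbitrary layers. A \emph{run} on $(i,j]$, where $i<j$, is a path from an entry in layer $i$ to an exit in layer $j$. For every symbol $X$, we build a network of polylogarithmic width such that:
\begin{enumerate}[(a)]
\item if $s(X,i,j)<\infty$, some run on $(i,j]$ has a trivial word and price $s(X,i,j)$;
\item for every run on $(i,j]$, price plus defect is at least $s(X,i,j)$;
\item runs on disjoint intervals use disjoint sets of labels.
\end{enumerate}
Networks of different symbols use disjoint labels. For a terminal $a$, each layer has an entry and a separate exit. If $c_i(a)<\infty$, an edge with the empty word and price $c_i(a)$ joins the entry of layer $i-1$ to the exit of layer $i$.

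We treat nonterminals by induction along the order of the components. Fix $X$ and use the notation above. Every symbol of $\Delta$ already has a network, which does not depend on its tag.

\emph{Construction.} Take a finite automaton for $\cR$ whose initial state has no incoming transition. Create a \emph{control vertex} $(i,v)$ for every layer $i$ and state $v$. The control vertices with the initial state are the entries, and those with an accepting state are the exits. For each transition $v\xrightarrow{t}v'$, add a copy of the network of $t$ with unchanged labels, and attach it in two stages.

First, consider each edge that leaves an entry of this copy, say in layer $i$, and each rule $A\to tB_1\cdots B_k$. If $v$ is the initial state, consider only the rules for the start symbol and omit $\bar A$ from their control words. Annotate each letter of the control word, in all possible ways, by a value $z\le n$ whose window contains $i$. We require $z>i$ for an unbarred letter and $z\le i$ for a barred one. The annotation becomes part of the label. For each annotation, add a duplicate of the edge that starts at $(i,v)$. Prepend to its word the $\lambda$-fold thickening of the annotated control word, and add the cost of the rule to its price. These control labels are new.

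Second, for each edge that enters an exit of the copy, say in layer $j$, add a duplicate that ends at $(j,v')$. This includes the edges created in the first stage.

A run in the resulting network is an annotated script with $t_1\cdots t_r\in\cR$, together with runs of the networks of $t_1,\dots,t_r$ on consecutive nonempty intervals.

\emph{Property (a).} Take an optimal choice in \eqref{eq:local}, an optimal leftmost derivation of $t_1\cdots t_r$, and the runs provided by (a) for the $t_l$. If a pair of control letters joins steps that start in layers $i'<j'$, annotate both letters by the anchor of $(i',j']$. The control word and all inner words are then trivial.

\emph{Property (b).} Let $u$ be the defect of the annotated control word before thickening, and let $P$ be the rule cost of the script. Among letters with annotation $z$, all unbarred ones precede all barred ones, so every folding is forward. By (c), the inner runs use pairwise disjoint labels. By Fact~\ref{fact}(iii), (iv) and property (b) for the inner runs, price plus defect is at least
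\[
P+\lambda u+\sum_l s(t_l,i_{l-1},i_l).
\]
By Claim~\ref{clm:repair} and \eqref{eq:local}, this is at least $s(X,i,j)$.

\emph{Property (c).} Replace the network by a disjoint union of copies, one for each $z\in\{1,\dots,n\}$, each with its own labels. In copy $z$, keep only the layers in the window of $z$. Retain entries only in layers below $z$, and exits only in layers from $z$ on. Every run of copy $z$ covers position $z$, which gives (c). Every former run survives in the copy of its anchor, so (a) and (b) are preserved.

Each of the constantly many induction steps multiplies the width by $\log^{\Oh(1)}n$. Finally, take the network of $X_0$. Merge the entries of layer $0$ into a source and the exits of layer $n$ into a sink, and delete the other vertices of these two layers. Properties (a) and (b) give the value and tightness. A finite cost $c_i(a)$ appears only as a summand in prices of edges entering layer $i$.
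\end{proof}

Unbounded alphabets do not correspond to fixed grammars, but they give lattices directly.

\begin{lemma}\label{lem:large}
Given a string $S$ of length $n$ over any alphabet, one can construct in time $\Ot(n)$ tight lattices of length $n$ and width $\Oh(\log n)$ whose values are $\df S$ and $\dyck(S)$, respectively.
\end{lemma}

\begin{proof}
Use one vertex per layer. For each position $i$, add an edge into layer $i$ with the empty word and price $1$. For $\df S$, add a second edge with word $S[i]$ and price $0$.

For $\dyck(S)$, add the following one-letter edges for each $z\le n$ whose window contains $i$.
\begin{itemize}
\item If $i<z$, add $(\ttR,z)$ at price $1$. If moreover $S[i]$ is opening and has type $\tau$, add $(\tau,z)$ and $(\ttL,z)$ at price $0$.
\item If $i\ge z$, add $\overline{(\ttL,z)}$ at price $1$. If moreover $S[i]$ is closing and has type $\tau$, add $\overline{(\tau,z)}$ and $\overline{(\ttR,z)}$ at price $0$.
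\end{itemize}
In either lattice, a path with a folding gives a matching of $S$ whose cost is at most the price plus the number of unpaired letters. Conversely, an optimal matching gives a path of the same price with a trivial word. In the Dyck case, a pair $i<j$ uses the anchor of $(i,j]$ as $z$.
\end{proof}

\section{From Lattices to Menus}\label{sec:menu}

In this section, we remove the requirement that the chosen edges form a path.

\begin{lemma}\label{lem:menu}
Given a tight lattice of length $n$ and width $\log^{\Oh(1)}n$, one can construct in time $n^{1+o(1)}$ a tight menu of size $n^{1+o(1)}$ with the same value. For a fixed bound on the width, changing the price of an edge changes only the prices of $n^{o(1)}$ items.
\end{lemma}

Let $m\ge2$ bound the width. Subdivide every edge into $m$ edges, so that each carries at most one letter, and keep the price on the first. Put $q:=2^{\lceil\sqrt{\log n}\rceil}$. Append free edges with empty words until the length is $q^H$, for the least possible $H\ge1$. Then $H=\Oh(\sqrt{\log n})$. A \emph{block of level $h$} is a range of layers from $jq^h$ to $(j+1)q^h$.

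\begin{definition}[Tree of Copies]
A \emph{copy of level $h\ge1$} is associated with a block of level $h$ and with endpoints $x,y$ in the first and last layer of that block, where $y$ is reachable from $x$. The root has level $H$, and its endpoints are the source and the sink. A copy of level $h\ge2$ has a new child for each of its $q$ sub-blocks and each such pair of endpoints of that sub-block. A copy of level $1$ has a new child, a \emph{leaf}, for each edge of its block. Children are ordered by their sub-blocks, with ties broken arbitrarily.
\end{definition}

A copy of level $h$ has at most $(qm^2)^h$ leaves below it. Put $w_h:=2(qm^2)^h$. A copy $\gamma$ of level $h\ge1$ \emph{owns} the following fresh words, each of length $w_h$:
\begin{itemize}
\item a word $C_{\gamma,v}$ for each vertex $v$ in a first or last layer of one of its sub-blocks;
\item a word $D_\delta$ for each child $\delta$ that is not a leaf.
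\end{itemize}

\begin{definition}[The Menu]
A leaf with parent $\gamma$, corresponding to an edge from $x$ to $y$ with word $Z$, contributes the optional item $C_{\gamma,x}^{-1}\,Z\,C_{\gamma,y}$ at the price of that edge. Any other child $\delta$ of $\gamma$, with endpoints $x,y$, contributes
\[
\underbrace{D_\delta}_{\text{mandatory}},\quad
\underbrace{D_\delta^{-1}C_{\gamma,x}^{-1}C_{\delta,x}}_{\text{optional entry}},\quad
\text{the items of its children},\quad
\underbrace{C_{\delta,y}^{-1}C_{\gamma,y}D_\delta}_{\text{optional exit}},\quad
\underbrace{D_\delta^{-1}}_{\text{mandatory}}.
\]
The root $\rho$, with endpoints $x,y$, contributes a mandatory entry $C_{\rho,x}$, the items of its children, and a mandatory exit $C_{\rho,y}^{-1}$. Only leaves have nonzero prices.
\end{definition}

The word $D_\delta$ ties the entry of $\delta$ to its exit. It is paired across the contents of $\delta$ only when $\delta$ is unused, so it does not obstruct the letters of the chosen path.

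\begin{claim}\label{clm:complete}
For every path of the lattice, the menu has a solution with the same price whose word is the same element of the free group.
\end{claim}

\begin{proof}
Starting at the root, select in each sub-block the child that agrees with the path, together with its entry and exit, and recurse. An unselected subtree contributes properly nested words $D\cdots D^{-1}$, which cancel. By induction on the level, a selected child of $\gamma$ with endpoints $x,y$ contributes $C_{\gamma,x}^{-1}VC_{\gamma,y}$ in the free group, where $V$ is the word of the corresponding subpath. At the root, all words $C$ cancel.
\end{proof}

\begin{claim}\label{clm:sound}
For every solution of the menu, the lattice has a path whose price plus defect is no larger.
\end{claim}

\begin{proof}
Let the solution have price $P$ and word $W$, and let $V$ be the projection of $W$ onto the labels of the lattice. Call a copy \emph{faulty} if some word that it owns occurs in the solution a different number of times than its inverse. All labels of that word have nonzero excess. Writing $h(\gamma)$ for the level of $\gamma$, Fact~\ref{fact}(iii) gives
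\begin{equation}\label{eq:fault}
\df W\ge\df V+\sum_{\gamma\text{ faulty}}w_{h(\gamma)}.
\end{equation}

Call a copy \emph{active} if its entry and exit are both selected, and \emph{idle} if neither is. A leaf is active if its item is selected, and idle otherwise. The root is active.

Suppose that $\gamma$ is not faulty and is active or idle. Balance of the words $D_\delta$ shows that each child is active or idle. Balance of the words $C_{\gamma,v}$ is then flow conservation for the active children, viewed as arcs between their endpoints. Proceeding through the sub-blocks from left to right, we obtain two cases. If $\gamma$ is idle, all its children are idle. If $\gamma$ is active, it has exactly one active child in each sub-block, and these children form a path between the endpoints of $\gamma$.

Apply this from the root down, stopping at the topmost faulty copies. Each of these is active or idle. For each such copy $\gamma$, discard all selected leaves below it. If $\gamma$ is active, put in their place an arbitrary lattice path between its endpoints, which exists by the definition of a copy. The result is a source--sink path, with its edges in the correct order.

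For a copy of level $h$, we delete at most $(qm^2)^h$ letters of $V$, insert at most $q^h$ letters, and add at most $mq^h$ to the price. By Fact~\ref{fact}(ii), price plus defect increases by at most $(qm^2)^h+(m+1)q^h\le w_h$. By \eqref{eq:fault}, the total for the path is at most $P+\df W$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:menu}]
Claim~\ref{clm:sound}, together with Claim~\ref{clm:complete} applied to an optimal path with a trivial word, gives the value and tightness. No label occurs twice in an item.

There are at most $(qm^2)^{H-h}$ copies of level $h$, counting leaves as level $0$. The items of each, excluding those of its children, have size $\Oh(w_{h+1})$. The total size is therefore
\[
\Oh\big(H(qm^2)^{H+1}\big)=n\cdot2^{\Oh(\sqrt{\log n}\,\log\log n)}.
\]
Reachability between the boundary layers of all blocks is computed by graph searches in time $Hq^Hm^{\Oh(1)}$. Finally, each edge corresponds to at most $m^{2H}=n^{o(1)}$ leaves.
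\end{proof}

\section{From Menus to Four Letters}\label{sec:four}

We first introduce a relaxation of the defect in which bulk cancellations are cheap.

\begin{definition}
A \emph{grouping} of $W$ is a partition of its positions into \emph{groups} such that all letters of a group have the same label and no two groups cross. That is, there are no positions $i<j<i'<j'$ with $i,i'$ in one group and $j,j'$ in another. A group is \emph{unbalanced} if its excess is nonzero. Let $\gr W$ be the least number of unbalanced groups in a grouping of $W$.
\end{definition}

A folding together with its unpaired letters is a grouping, so $\gr W\le\df W$. Conversely, a group of excess $e$ can be split into non-crossing pairs and $|e|$ singletons. Hence $\df W$ is at most the total absolute excess of any grouping.

\begin{lemma}\label{lem:drift}
Suppose that for each label $\sigma$ of $W$ there is a homomorphism $\chi$ from the free group to $\mathbb Z$ with $\chi(\sigma)=1$ and $|\chi(V)|\le\beta$ for every substring $V$ of $W$. Then a grouping of $W$ with $d$ unbalanced groups has total absolute excess at most $2\beta d$.
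\end{lemma}

\begin{proof}
A \emph{gap} of a group is the open interval between two consecutive elements of it. Any other group lies entirely inside or entirely outside a gap. Call a gap of an unbalanced group \emph{dirty} if it contains an unbalanced group, and charge it to the one that starts first. No group is charged twice. Two gaps containing it would be nested, and the owner of the inner gap would lie in the outer gap and start earlier. So there are at most $d$ dirty gaps.

Cut the unbalanced groups at their dirty gaps, obtaining at most $2d$ pieces. The substring spanned by a piece consists of the piece and of whole balanced groups. Applying the homomorphism for the label of the piece shows that its absolute excess is at most $\beta$.
\end{proof}

For a word $V^{(2)}$, the lemma applies with $\beta=1$: on every prefix, the excess of $\sigma_1$ minus that of $\sigma_2$ is $0$ or $1$. Thus $2\df V=\df{V^{(2)}}\le2\gr{V^{(2)}}$. Since $V^{(4)}$ is the $2$-fold thickening of $V^{(2)}$, we obtain
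\begin{equation}\label{eq:thick}
\gr{V^{(4)}}\ge\df{V^{(2)}}=2\df V.
\end{equation}

\begin{lemma}\label{lem:word}
Given a menu, form a word $W$ by writing $Z^{(4)}$ for each mandatory item $Z$, and $R\,Z^{(4)}R^{-1}$ for each optional item $Z$ of price $p$, where $R$ is a fresh word of length $2|Z|+p$. Let $K_0$ be the sum of $4|Z|$ over the optional items. Then $\gr W\ge K_0+2\,\val$. If the menu is tight, then also $\df W\le K_0+2\,\val$.
\end{lemma}

\begin{proof}
For the upper bound, take an optimal solution with a trivial word and fold its thickening completely. For an unselected item, pair $R$ with $R^{-1}$ and leave the $4|Z|$ letters between them unpaired. For a selected optional item, leave the $4|Z|+2p$ letters of $R$ and $R^{-1}$ unpaired.

For the lower bound, take any grouping of $W$. Call an optional item \emph{sealed} if some letter of its word $R$ shares a group with its complement. The labels in $Z^{(4)}$ are distinct and its groups cannot cross this group, so a sealed item contains $4|Z|$ singletons. In an unsealed optional item, the letters of $R$ and $R^{-1}$ form $4|Z|+2p$ singletons. The unsealed and mandatory items form a solution, say with price $P$ and word $V$. The grouping restricts to a grouping of $V^{(4)}$ without splitting any group. By \eqref{eq:thick}, there are at least $K_0+2P+2\df V$ unbalanced groups in total.
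\end{proof}

It remains to reduce the alphabet. Assign to each label $\sigma$ a word $h_\sigma$, its \emph{key}, that avoids a special label $a$. Define a letter-by-letter encoding by
\[
\Phi(\sigma):=h_\sigma\,a\,h_\sigma^{-1},\qquad\Phi(\bar\sigma):=h_\sigma\,\bar a\,h_\sigma^{-1}.
\]
Complementary letters have inverse images, and each image folds onto itself except for its middle letter. Hence $\df{\Phi(W)}\le\df W$. Call the keys \emph{Sidon} if the group elements $h_\sigma h_\tau^{-1}$, over all ordered pairs $\sigma\ne\tau$, are pairwise distinct and different from $1$.

\begin{lemma}\label{lem:keys}
Suppose that the keys are Sidon. If $\Phi(W)$ has a grouping in which $e$ groups of label $a$ are unbalanced and the other groups have total absolute excess $d$, then $\gr W\le e+14d$.
\end{lemma}

\begin{proof}
Split the groups of key letters into pairs and $d$ singletons. Divide $W$ into at most $2d+1$ \emph{segments}: each letter whose image contains such a singleton is a segment, and so is each maximal run of other letters. Identify position $i$ of $W$ with the middle letter of its image, and write $\sigma(i)$ for its label in $W$. The groups of label $a$ then form a non-crossing partition of the positions of $W$. Its groups may mix labels, and we repair this.

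Let $g(i)$ be the product, in the free group, of the \emph{paired} key letters to the left of $i$. The key letters of an image without singletons multiply to $1$. Hence each segment $S$ has an element $g_S$ with $g(i)=g_Sh_{\sigma(i)}$ for all $i\in S$; for a one-letter segment this just defines $g_S$. If $i\in S$ and $j\in T$ share a group, then the paired key letters between them are paired with each other. So $g(i)=g(j)$, that is,
\begin{equation}\label{eq:offset}
h_{\sigma(i)}h_{\sigma(j)}^{-1}=g_S^{-1}g_T.
\end{equation}
If $g_S=g_T$, and in particular if $S=T$, this forces $\sigma(i)=\sigma(j)$. Otherwise, the Sidon property shows that $S$ and $T$ determine both labels.

A \emph{link} is a pair of consecutive elements of a group that lie in different segments. Links do not cross. The pairs of segments joined by a link therefore form an outerplanar graph on at most $2d+1$ vertices, so there are at most $4d$ such pairs. We make two modifications.

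\emph{Groups meeting at least three segments.} Consider a link of such a group between segments $S<T$. The group has an element before $S$ or after $T$, so no other link between $S$ and $T$ encloses this one. As the links between $S$ and $T$ are nested, these groups have at most $4d$ links in total. Split each of them by segments. A group meeting $t\ge3$ segments has $t-1\ge 2t/3$ links, so we get at most $6d$ pieces. Each has a single label, and splitting creates no crossing.

\emph{Groups meeting exactly two segments $S<T$ with $g_S\ne g_T$.} For each such pair of segments, replace all these groups by two: the union of their parts in $S$, and the union of their parts in $T$. This gives at most $8d$ new groups, each with a single label by \eqref{eq:offset}.

To see that the unions create no crossing, let $x<x'$ be consecutive elements of the union in $S$. Let $Q$ be an original group with an element in $(x,x')$; it is not one of the groups merged into this union. We claim that $Q\subseteq(x,x')$. This is clear if $x$ and $x'$ came from the same group. Otherwise their groups have elements $y,y'\in T$, respectively, and $x<x'<y'<y$. Since $Q$ crosses neither group, $Q\subseteq(x,x')\cup(y',y)\subseteq S\cup T$. If $Q$ met $T$, it would have been merged, so the claim follows. In particular, $Q$ lies in one segment and is left unchanged. The union in $T$ is symmetric.

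All other groups already have a single label. We obtain a grouping of $W$ with at most $e+6d+8d$ unbalanced groups.
\end{proof}

\begin{lemma}\label{lem:four}
For every $r\ge2$, there is an explicit letter-by-letter encoding $\psi$ of words with $r$ labels by words with two labels, using $\Oh(\log^5r)$ letters per letter, such that
\[
\gr W\le\df{\psi(W)}\le\df W\qquad\text{for all }W.
\]
\end{lemma}

\begin{proof}
We compose two encodings of the form $\Phi$, so the upper bound is automatic.

\emph{From $r$ labels to $\Oh(\log r)$ labels.} Let $\ell:=\lceil\log r\rceil$. Give the labels distinct codes $u_\sigma\in\{b,c\}^\ell$ and put $h_\sigma:=u_\sigma u_\sigma$. For $\sigma\ne\tau$, the reduced form of $h_\sigma h_\tau^{-1}$ starts with $u_\sigma$ and ends with $u_\tau^{-1}$, so these keys are Sidon. Let $t:=56\ell$, and let $W_1$ be the encoding of $W$ with the thickened keys $h_\sigma^{(t)}$.

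Take a grouping of $W_1$ with $e$ unbalanced groups of label $a$ and $d'$ other unbalanced groups. For some $j$, at most $d'/t$ unbalanced groups have label $b_j$ or $c_j$. Projecting onto $\{a,b_j,c_j\}$ gives a grouping of the encoding of $W$ with the keys $h_\sigma$. On every prefix of this encoding, the excess of each key label lies in $[0,2\ell]$. By Lemma~\ref{lem:drift}, applied to the key letters alone, their groups have total absolute excess at most $4\ell d'/t$. Lemma~\ref{lem:keys} gives $\gr W\le e+56\ell d'/t=e+d'$. Hence $\gr W\le\gr{W_1}$.

\emph{From $\Oh(\log r)$ labels to two labels.} Number the labels of $W_1$ from $1$ to $r':=2t+1$, and put $n_j:=j+2r'j^2$. For $i\ne j$, the difference $n_i-n_j$ determines $i-j$ by its residue modulo $2r'$, and then determines $i+j$. So the keys $b^{n_j}$ are Sidon. Let $W_2$ be the encoding of $W_1$ with these keys. Give $a$ weight $1$ and $b$ weight $14$. By Lemma~\ref{lem:keys}, every folding of $W_2$ leaves weight at least $\gr{W_1}$ unpaired.

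Let $\psi(W)$ be the encoding of $W_1$ with the keys $b^{14n_j}$. Lemma~\ref{lem:weights} gives $\df{\psi(W)}\ge\gr{W_1}$. The two encodings expand a letter by factors $\Oh(\ell^2)$ and $\Oh(\ell^3)$.
\end{proof}

We now assemble the static reduction.

\begin{proof}[Proof of Main Theorem~\ref{thm:static}]
Construct the lattice of Lemma~\ref{lem:grammar} or Lemma~\ref{lem:large}. If it has no source--sink path, report that $S$ has no derivation. Otherwise it is tight, and its value $\val$ is the number we seek. Lemmas~\ref{lem:menu} and~\ref{lem:word} give a word $W$ of length $n^{1+o(1)}$ and an integer $K_0$ with $\gr W=\df W=K_0+2\,\val$. Number the labels of $W$ and put $R:=\psi(W)$, writing $\mathtt A,\mathtt U,\mathtt C,\mathtt G$ for $a,\bar a,b,\bar b$. Lemma~\ref{lem:four} gives $\df R=K_0+2\,\val$, so
\[
\val=\frac{|R|-K_0}{2}-\score(R).
\]
Every step is deterministic and takes time $n^{1+o(1)}$.
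\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
By Main Theorem~\ref{thm:static}, every listed exponent is at most that of four-letter RNA Folding. That problem is a special case of RNA Folding over unbounded alphabets, and by Lemma~\ref{lem:chang} it reduces in linear time to ten-letter Dyck Edit Distance. The latter is a special case of all the remaining problems.
\end{proof}

\section{Dynamic RNA Folding and Dyck Edit Distance}\label{sec:dynamic}

For the dynamic equivalence, we arrange that the input influences only the prices of the menu.

\begin{proof}[Proof of Main Theorem~\ref{thm:dynamic}]
Store the string in order in an array of $n=\Oh(N)$ cells, with blanks in the unused cells. The sparse table of Itai, Konheim, and Rodeh \cite{IKR81} implements an update by changing amortized $\Oh(\log^2N)$ cells. In the erasable grammar for \LED, add the blank as a terminal that can be deleted at no cost. The score of the array is then the edit distance of the string to the language.

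Changing one cell changes this score by at most a constant $\mu$. Define a profile by $c_i(a):=0$ if cell $i$ holds $a$, and $c_i(a):=\mu$ otherwise. By the choice of $\mu$, the number $s(X_0,0,n)$ equals the score of the array. All costs are finite, so by Lemma~\ref{lem:grammar} a change of one cell affects only the prices in one layer of the lattice. By Lemma~\ref{lem:menu}, it changes the prices of $n^{o(1)}$ items, each by at most $\log^{\Oh(1)}n$.

In Lemma~\ref{lem:word}, reserve for each optional item enough fresh labels for its largest possible price. Changing its price by one inserts or deletes one letter in each of $R$ and $R^{-1}$, and leaves $K_0$ unchanged. The encodings $\psi$ and $\phi$ are now fixed and act letter by letter. We locate the affected positions by maintaining prefix sums of the encoded item lengths.

Thus one update becomes amortized $N^{o(1)}$ updates to a string of length $N^{1+o(1)}$, and one query becomes one query.
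\end{proof}

The same observation lets us store a whole graph in the prices of a menu.

\begin{proof}[Proof of Main Theorem~\ref{thm:universal}]
Let the vertex set be $[n]:=\{1,\dots,n\}$. We describe a nondeterministic program with a stack and a register. The register holds $\bot$ or a tuple $x\in[n]^k$. In each step, the program may \emph{test} a set $F\subseteq[n]^2$ of pairs and write a \emph{stack word}. For $g=1,2,3$, it does the following.
\begin{enumerate}
\item In one step, change the register from $\bot$ to any $x$, and test $\{(x_i,x_j):i<j\}$.
\item For $g'=g-1,\dots,1$ and $i=k,\dots,1$, take one step that keeps the register, chooses any $v\in[n]$, writes the letter $\overline{[g',g,i,v]}$, and tests $\{(v,x_j):j\le k\}$.
\item In one step, reset the register to $\bot$ and write $[g,g',1,x_1]\cdots[g,g',k,x_k]$ for $g'=3,\dots,g+1$, in this order.
\end{enumerate}
There are $T=\Oh(k)$ steps, each with $\Oh(n^{k+1})$ possible transitions.

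The menu starts with the mandatory letter $\langle0,\bot\rangle$ and ends with the mandatory letter $\overline{\langle T,\bot\rangle}$. In between, it has two lists of optional items for each step $t=1,\dots,T$. The first consists of the letters $(e,t)$ for all $e\in[n]^2$, in increasing order. Such an item has price $0$ if $e$ is an edge of $G$, and price $1$ otherwise; pairs $(v,v)$ are not edges. The second list has a free item for each transition of step $t$. A transition from $x$ to $x'$ that tests $F$ and writes $V$ has the word
\[
\Big(\prod_{e\in F}(e,t)\Big)^{-1}\ \overline{\langle t-1,x\rangle}\ V\ \langle t,x'\rangle,
\]
where the product is in increasing order.

Suppose that $G$ has a $3k$-clique. Split it into three tuples, and select the transitions of the corresponding execution together with the pairs they test. The price is $0$. The test letters cancel, then the register letters cancel, and finally the stack words cancel. So $\val=0$.

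Conversely, suppose that $\val=0$. Then some solution has price $0$ and excess $0$ for every label. The register labels force exactly one transition per step, with consistent registers. The stack labels force the vertex $v$ chosen for $(g',g,i)$ to be the $i$-th vertex of tuple $g'$. Every tested pair is supplied by a free item, so it is an edge. Hence the three tuples form a $3k$-clique.

Let $U_G$ be the four-letter string obtained through Lemmas~\ref{lem:word} and~\ref{lem:four}. A menu of value $0$ is tight, so $\df{U_G}=K_0$ if $G$ has a $3k$-clique. Otherwise, $\df{U_G}\ge K_0+2$. The length of $U_G$ is $\Ot(n^{k+1})$.

Only $\Oh(n^2)$ prices depend on $G$. Let $U$ be the string obtained with all prices $0$, reserving labels as in the previous proof. Raising a price to $1$ inserts the images of two letters at known positions, so $\Ot(n^2)$ insertions turn $U$ into $U_G$. For Dyck Edit Distance, apply Lemma~\ref{lem:chang}.
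\end{proof}

\subparagraph*{Dynamic Context-Free Recognition.}
The last menu also gives an instance of membership in a fixed language. Encode each label as $hah^{-1}$, where $h\in\{b,c\}^*$ is its binary code. These conjugates of $a$ generate a free subgroup and form a basis of it, so a word is trivial exactly when its encoding is. Precede each item by a mark that says mandatory, optional, or forbidden, and forbid the items of non-edges. A pushdown automaton can guess a solution and reduce its word on the stack. So there is a fixed context-free language and a string of length $N=\Ot(n^{k+1})$ into which any $3k$-Clique instance is loaded by $\Oh(n^2)$ substitutions. Any polynomial advantage over rerunning Valiant's parser after each update therefore has the consequence for $3k$-Clique stated in the introduction.

\subparagraph*{The Role of Erasability.}
Suppose that the edges of $G$ have weights in $\{0,\dots,n^{k-1}\}$. In the encoding above, append to each item $(e,t)$ the weight of $e$ in unary, and charge the automaton $1$ for each unary symbol of a selected item. This is a fixed scored grammar. The input still has length $\Ot(n^{k+1})$, and its score is the minimum weight of a $3k$-clique. Extending Main Theorem~\ref{thm:static} to all scored grammars would thus solve this problem in time $n^{(k+1)(3+\omega)/2+o(1)}$, far below the bound of \cite{AV26} for large $k$.

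\begin{thebibliography}{NPSVXY25}
\small

\bibitem[ABV15]{ABV15}
A.~Abboud, A.~Backurs, and V.~Vassilevska Williams.
If the current clique algorithms are optimal, so is Valiant's parser.
FOCS 2015; \emph{SIAM J. Comput.} 47(6), 2018.

\bibitem[AP72]{AP72}
A.~V. Aho and T.~G. Peterson.
A minimum distance error-correcting parser for context-free languages.
\emph{SIAM J. Comput.} 1(4), 1972.

\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem[BGKM16]{BGKM16}
M.~Brandenbursky, \'S.~R. Gal, J.~K\k{e}dra, and M.~Marcinkowski.
The cancellation norm and the geometry of bi-invariant word metrics.
\emph{Glasgow Math. J.} 58(1), 2016.

\bibitem[BGSV19]{BGSV19}
K.~Bringmann, F.~Grandoni, B.~Saha, and V.~Vassilevska Williams.
Truly subcubic algorithms for language edit distance and RNA folding via fast bounded-difference min-plus product.
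\emph{SIAM J. Comput.} 48(2), 2019.

\bibitem[C15]{C15}
Y.-J. Chang.
Hardness of RNA folding problem with four symbols.
arXiv:1511.04731, 2015; CPM 2016.

\bibitem[CDXZ22]{CDXZ22}
S.~Chi, R.~Duan, T.~Xie, and T.~Zhang.
Faster min-plus product for monotone instances.
STOC 2022.

\bibitem[CKM20]{CKM20}
P.~Charalampopoulos, T.~Kociumaka, and S.~Mozes.
Dynamic string alignment.
CPM 2020.

\bibitem[Gre65]{Gre65}
S.~A. Greibach.
A new normal-form theorem for context-free phrase structure grammars.
\emph{J. ACM} 12(1), 1965.

\bibitem[Gre73]{Gre73}
S.~A. Greibach.
The hardest context-free language.
\emph{SIAM J. Comput.} 2(4), 1973.

\bibitem[HNS25]{HNS25}
B.~Hu, J.~Nogler, and B.~Saha.
Hardness of dynamic tree edit distance and friends.
arXiv:2511.09842, 2025.

\bibitem[IKR81]{IKR81}
A.~Itai, A.~G. Konheim, and M.~Rodeh.
A sparse table implementation of priority queues.
ICALP 1981.

\bibitem[JPSX26]{JPSX26}
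C.~Jin, J.~Park, B.~Saha, and Y.~Xu.
Deterministic monotone min-plus product and convolution.
ICALP 2026; arXiv:2605.07150.

\bibitem[MNU15]{MNU15}
A.~Myasnikov, A.~Nikolaev, and A.~Ushakov.
Knapsack problems in groups.
\emph{Math. Comp.} 84, 2015.

\bibitem[NJ80]{NJ80}
R.~Nussinov and A.~B. Jacobson.
Fast algorithm for predicting the secondary structure of single-stranded RNA.
\emph{Proc. Natl. Acad. Sci. USA} 77(11), 1980.

\bibitem[NP85]{NP85}
J.~Ne\v{s}et\v{r}il and S.~Poljak.
On the complexity of the subgraph problem.
\emph{Comment. Math. Univ. Carolin.} 26(2), 1985.

\bibitem[NPSVXY25]{NPSVXY25}
J.~Nogler, A.~Polak, B.~Saha, V.~Vassilevska Williams, Y.~Xu, and C.~Ye.
Faster weighted and unweighted tree edit distance and APSP equivalence.
STOC 2025.

\bibitem[Ope26]{Ope26}
OpenAI.
An upper bound of 9/4 for the matrix multiplication exponent.
Preprint, github.com/openai/math, 2026.

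\bibitem[SS78]{SS78}
A.~Salomaa and M.~Soittola.
\emph{Automata-Theoretic Aspects of Formal Power Series}.
Springer, 1978.

\bibitem[SSTVZ21]{SSTVZ21}
J.~Schmidt, T.~Schwentick, T.~Tantau, N.~Vortmeier, and T.~Zeume.
Work-sensitive dynamic complexity of formal languages.
arXiv:2101.08735, 2021.

\bibitem[Val75]{Val75}
L.~G. Valiant.
General context-free recognition in less than cubic time.
\emph{J. Comput. Syst. Sci.} 10(2), 1975.

\end{thebibliography}

\end{document}
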